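\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{protocol}{Protocol}
\newtheorem{recipe}{Recipe}

\newcommand{\rs}{Ruzsa--Szemer\'edi}
\newcommand{\RS}{\mathrm{RS}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\col}{\mathrm{col}}

\title{Dense \rs\ Hypergraphs\\ with Induced Matchings of Linear Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $r\ge 3$ we construct $r$-uniform hypergraphs with $n$ vertices and $n^{r-o(1)}$ edges that decompose into induced matchings, each covering a fixed fraction of the vertices. The fraction can be any constant below $3/5$ when $r=3$. In general it comes within $O(r^{-3})$ of $1-1/r$, above which only boundedly many matchings are possible. The number of matchings is $n^{r-1-o(1)}$, which is optimal up to the $o(1)$ term, whereas the known technique for linear-size matchings yields $n^{\Omega(1/\log\log n)}$. As a consequence, a one-pass streaming algorithm that beats the ratio $2/3$ for maximum matching in $3$-uniform hypergraphs needs $n^{3-o(1)}$ bits of memory. The hypergraphs come from a communication protocol in which the carries of an addition are checked by all players but one, and are hidden from the remaining player.
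\end{abstract}

\section{Introduction}

A matching in an $r$-uniform hypergraph (an $r$-graph, for short) is \emph{induced} if the vertices it covers span no other edge. For $0<\rho<1$, let $\RS_r(n,\rho)$ be the largest $t$ for which the edges of some $n$-vertex $r$-graph can be partitioned into $t$ induced matchings, each covering at least $\rho n$ vertices. Counting edges shows that $\RS_r(n,\rho)=O(n^{r-1})$ for fixed $\rho$. The basic question is how close one can come to this bound.

For graphs the question goes back to Ruzsa and Szemer\'edi \cite{RSz}. They proved that $\RS_2(n,\rho)=o(n)$, and used Behrend's sets \cite{Be} to obtain $\Omega(n)$ induced matchings of size $n^{1-o(1)}$. Alon, Moitra and Sudakov \cite{AMS}, building on work of Fox and Loh \cite{FL}, showed that matchings of size $n^{1-o(1)}$ can even decompose a nearly complete graph. Alon and Shraibman \cite{AS} derived these constructions from Number On the Forehead protocols, following a connection observed in \cite{LPS}, and extended them to hypergraphs. In all of these dense constructions the matchings cover a vanishing fraction of the vertices.

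Far fewer matchings are available once their size must be linear. Fischer, Lehman, Newman, Raskhodnikova, Rubinfeld and Samorodnitsky \cite{F} constructed $n^{\Omega(1/\log\log n)}$ of them. Goel, Kapralov and Khanna \cite{GKK} obtained the same number for every $\rho<1/2$, and showed how such graphs give lower bounds for streaming algorithms. The constant $1/2$ cannot be increased, see \cite{FHS,JXLX}. The same subpolynomial count appears in the recent work on streaming matching \cite{AJX,LNNS}. Whether $n^{\Omega(1)}$ is possible is raised as an open problem in the survey of Conlon and Fox \cite{CF}. We know of no published construction, of any uniformity, with polynomially many induced matchings of linear size.

The first aim of this paper is to determine the exponent of $\RS_r(n,\rho)$ for every $r\ge3$ and for most of the relevant range of $\rho$. Put
\[
\rho_r=\frac{r(r-2)}{r^2-r-1}=1-\frac1r-\frac{1}{r(r^2-r-1)} ,
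\]
so that $\rho_3=3/5$, $\rho_4=8/11$ and $\rho_5=15/19$.

\begin{theorem}\label{main}
For every $r\ge3$ and every $\rho<\rho_r$ there is a constant $C$ such that, for all large $n$,
\[
\RS_r(n,\rho)\ \ge\ n^{r-1}\cdot 2^{-C(\log n)^{6/7}(\log\log n)^2}.
\]
The hypergraphs giving this bound are $r$-partite.
\end{theorem}

There is little room in either parameter. This is shown by the following extension of two standard facts about graphs.

\begin{proposition}\label{upper}
Fix $r\ge2$ and $\rho>0$. Then $\RS_r(n,\rho)=o(n^{r-1})$. If $\rho>1-1/r$, then $\RS_r(n,\rho)\le 1/(r\rho-r+1)$.
\end{proposition}

Thus the maximum number of matchings falls from $n^{r-1-o(1)}$ to a constant within an interval of values of $\rho$ whose length is $O(r^{-3})$.

The second aim is to deduce that approximating a maximum matching of a hypergraph in one pass, even within a fixed constant factor, requires almost as much memory as storing the input.

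\begin{theorem}\label{stream}
Let $r\ge3$ and $\alpha>\frac{r-1}{2r-3}$. Suppose that a randomized algorithm reads the edges of an $n$-vertex $r$-graph once, in arbitrary order, and with probability at least $2/3$ outputs a matching whose size is at least $\alpha$ times the maximum. Then it uses $n^{r-o(1)}$ bits of memory.
\end{theorem}

The proof applies already when the edges are split between two parties and the first sends a single message to the second. In that model the ratio $1/2$ costs only $O(n\log n)$ bits, as the first party can send a maximum matching of its own edges. Note that $\frac{r-1}{2r-3}$ tends to $1/2$ as $r$ grows.

Our argument makes essential use of a third vertex in each edge. It does not settle the corresponding question for graphs, and Section~\ref{summary} explains where it stops.

The paper is organized as follows. Section~\ref{recipe-sec} describes the protocols we use, states a recipe that turns them into hypergraphs, and illustrates it with a version of the construction of \cite{F,GKK}. Section~\ref{main-sec} gives the new protocol and proves Theorem~\ref{main}. The recipe is justified in Section~\ref{recipe-proof}. Section~\ref{conseq} contains the proofs of Proposition~\ref{upper} and Theorem~\ref{stream}, and Section~\ref{summary} is a short summary.

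\section{From protocols to induced matchings}\label{recipe-sec}

\subsection{Background and notation}

\paragraph{General notation.}
We write $[k]=\{1,\ldots,k\}$ and $\Z_q=\Z/q\Z$. Logarithms are to base $2$ unless written $\ln$. Floors, signs and reduction modulo a number act on vectors coordinatewise, and $\mathbf 1$ is the all-ones vector. Throughout, $k=r-1\ge2$. Implicit constants may depend on $k$ and on the error parameter $\eps$.

We use Hoeffding's inequality \cite{Ho}: if $W$ is a sum of $m$ independent random variables, each confined to an interval of length $b$, then
\begin{equation}\label{hoeffding}
\Pr\big[\,|W-\E W|\ge u\,\big]\le 2\exp\big(-2u^2/(mb^2)\big).
\end{equation}

\paragraph{Label tests.}
There are $k+1$ players $P_0,P_1,\ldots,P_k$, one for each vertex of an edge, and a dealer. The dealer holds a \emph{label} $s$ and gives each player a \emph{share}. The players are then shown a label $y$, and each of them accepts or rejects, looking only at $y$ and at his own share. Their goal is to check that $y=s$, although no single share may say much about $s$. With two players this is the Number On the Forehead picture of \cite{LPS,AS}, in which the dealer is the party that sees both shares but not $y$.

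Formally, a \emph{label test} consists of a finite set $Y$ of labels, finite sets $\Omega_0,\ldots,\Omega_k$ of shares, and for every $y\in Y$ sets $A_{y,a}\subseteq\Omega_a$ of accepted shares $(0\le a\le k)$ and maps
\[
\pi_{y,a}:A_{y,0}\to A_{y,a}\qquad(a\in[k]).
\]
A dealer with label $s$ gives some $\omega\in A_{s,0}$ to $P_0$ and gives $\pi_{s,a}(\omega)$ to $P_a$. The test has \emph{error} $\eps$ and \emph{leakage} $\lambda$ if the following conditions hold.

\begin{description}
\item[Soundness.] If $\omega\in A_{s,0}\cap A_{y,0}$ and $\pi_{s,a}(\omega)\in A_{y,a}$ for all $a\in[k]$, then $y=s$.
\item[Completeness.] $|A_{y,0}|\ge(1-\eps)|\Omega_0|$ for every $y\in Y$.
\item[Privacy.] For each $a\in[k]$ there is a probability distribution $\mu_a$ on $\Omega_a$ such that for all $y\in Y$ and $v\in\Omega_a$, and uniformly random $\omega\in\Omega_0$,
\[
\Pr\big[\omega\in A_{y,0}\text{ and }\pi_{y,a}(\omega)=v\big]\le\lambda\,\mu_a(v).
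\]
\end{description}
The \emph{size} of the test is $\max_{a\in[k]}|\Omega_a|$. The set $\Omega_0$ is not counted, and it will be much larger than the others.

\subsection{A recipe}

\begin{center}
\fbox{\begin{minipage}{0.92\textwidth}
\begin{recipe}[from a label test to a hypergraph]\label{rec}\
\begin{enumerate}
\item Choose a label test with small error and leakage $\lambda$.
\item Let $V_0$ be a random sample of $n_0$ elements of $\Omega_0$. For $a\in[k]$, let $V_a$ contain $\lceil\lambda n_0\mu_a(v)\rceil$ copies of each $v\in\Omega_a$.
\item For each label $y$, join the sampled shares $\omega\in A_{y,0}$ to copies of $\pi_{y,1}(\omega),\ldots,\pi_{y,k}(\omega)$, using no copy twice for this label.
\end{enumerate}
\end{recipe}
\end{minipage}}
\end{center}

The result of this procedure is as follows.

\begin{theorem}\label{recipe-thm}
For every $r\ge3$ and $\rho<\rho_r$ there are $\eps>0$ and $C_0$ with the following property. Suppose that a label test for $r$ players has label set $Y$, size $N$, error $\eps$ and leakage $k/(k-1)$. Then $\RS_r(n,\rho)\ge|Y|/2$ for every $n\ge C_0N$, and this is witnessed by an $r$-partite $r$-graph.
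\end{theorem}

We postpone the proof to Section~\ref{recipe-proof}. To prove Theorem~\ref{main} we will need a test of size $N$ with $N^{k-o(1)}$ labels.

\subsection{Applying Theorem~\ref{recipe-thm}: an example}\label{example}

The next lemma is the construction of \cite{F,GKK} in a form suited to $k$ players. A related version with several colors appears in \cite{AJX}. The lemma gives few labels by itself, but it will serve as a subroutine in Section~\ref{main-sec}.

\begin{lemma}\label{counter}
Let $0<\eps<1$ and let $\Sigma$ be a set with $2^\ell$ elements, $\ell\ge 2$. There are finite sets $\Theta$ and $K$ with $\log|K|=O(\ell\log\ell)$, and for all $\xi\in\Sigma$ and $a\in[k]$ a set $B_{\xi,a}\subseteq K$ and a map $\psi_{\xi,a}:\Theta\to K$, such that:
\begin{enumerate}
\item[(i)] If $\theta\in\Theta$ and $\psi_{\xi',a}(\theta)\in B_{\xi,a}$ for all $a\in[k]$, then $\xi=\xi'$.
\item[(ii)] For uniform $\theta$, with probability at least $1-\eps$ we have $\psi_{\xi,a}(\theta)\in B_{\xi,a}$ for all $a\in[k]$.
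\item[(iii)] For uniform $\theta$ and every $\kappa\in K$, $\ \Pr[\psi_{\xi,a}(\theta)=\kappa]\le\frac{k}{k-1}\cdot\frac1{|K|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\eta=\eps/(4k)$ and $D=\lceil4\ell/\eta^2\rceil$. By \eqref{hoeffding} and a union bound, a random choice gives vectors $w(\xi)\in\{\pm1\}^D$ with
\[
|\ip{w(\xi)}{w(\xi')}|\le\eta D\qquad\text{whenever }\xi\ne\xi'.
\]
Let $K=\Z_{kD}^D$. For $\kappa\in K$, write the residue of $\ip{w(\xi)}{\kappa}$ modulo $kD$ as $cD+b$, where $0\le c<k$ and $0\le b<D$. Call $\col_\xi(\kappa)=c\in\Z_k$ the \emph{color} of $\kappa$, and call $b$ its \emph{offset}. Adding $w(\xi)$ to $\kappa$ raises the color by one and preserves the offset. Identifying $[k]$ with $\Z_k$, let
\[
B_{\xi,a}=\big\{\kappa:\ \col_\xi(\kappa)\ne a,\ \text{ and the offset of $\kappa$ lies in }[\eps D/4,\,D-\eps D/4)\big\}.
\]
Let $\Theta=K\times(\Z_k\setminus\{0\})$, and define
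\[
\psi_{\xi,a}(\kappa,g)=\kappa+d\,w(\xi),\qquad\text{where }0\le d<k\text{ and }d\equiv a+g-\col_\xi(\kappa)\pmod k .
\]

For (i), suppose $\xi\ne\xi'$, let $\theta=(\kappa,g)$, and take $a=\col_\xi(\kappa)$. Passing from $\kappa$ to $\kappa'=\psi_{\xi',a}(\theta)$ changes the inner product with $w(\xi)$ by at most $(k-1)\eta D<\eps D/4$. If $\kappa'\in B_{\xi,a}$, the condition on its offset implies that $\col_\xi(\kappa')=\col_\xi(\kappa)=a$. This contradicts the definition of $B_{\xi,a}$.

For (ii), the element $\psi_{\xi,a}(\kappa,g)$ has color $a+g\ne a$, and it has the same offset as $\kappa$. This offset is uniformly distributed, so it falls outside the permitted interval with probability at most $\eps/2+1/D\le\eps$.

For (iii), the color of $\psi_{\xi,a}(\kappa,g)$ determines $g$, and there are $k$ possible values of $d$. Hence every element of $K$ has at most $k$ preimages in $\Theta$, while $|\Theta|=(k-1)|K|$.
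\end{proof}

Take $Y=\Sigma$, $\Omega_0=\Theta$, $\Omega_a=K$, $A_{y,a}=B_{y,a}$ and $\pi_{y,a}=\psi_{y,a}$, and let $A_{y,0}$ be the event in (ii). This is a label test with $2^\ell$ labels and size $2^{O(\ell\log\ell)}$. Theorem~\ref{recipe-thm} turns it into the bound $\RS_r(n,\rho)\ge n^{\Omega(1/\log\log n)}$.

The loss comes from the factor $\log\ell$. Also, $P_0$ does nothing toward soundness here. In the next section we apply Lemma~\ref{counter} only to a tiny part of the label, and use $P_0$ to extend the check to all of it.

\section{Applying Theorem~\ref{recipe-thm} to prove Theorem~\ref{main}}\label{main-sec}

Here is the idea. A label consists of $k$ vectors. For each such vector $s$, player $P_0$ holds a random point $x$ of a torus and one of the other players holds $z=x+s$. At each binary scale, $z-x$ can be read off without modular reduction, except in the few coordinates where $z$ is close to wrapping around. The players $P_1,\ldots,P_k$ are told these coordinates and check the corresponding digits of the label using Lemma~\ref{counter}.

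If this check succeeds although many other digits at the same scale are wrong, then a certain linear statistic of $x$ or of $z$ must be unusually large. Each player can reject such values on his own. As in the constructions of \cite{FL,AMS}, concentration of measure makes this rejection almost free. The exceptional coordinates are a function of $z$, which is uniformly distributed whatever the label is, so telling them to $P_1,\ldots,P_k$ reveals nothing. The only player who could learn from them is $P_0$, and he never sees them.

\subsection{The construction}

Fix $\eps>0$. Let $L$ be a sufficiently large integer, and put
\[
m=L^6,\qquad \Delta=L\sqrt{m\ln m}=L^4\sqrt{6\ln L}.
\]
The index $j$ always ranges over the $L$ \emph{scales} $0,1,\ldots,L-1$.

\paragraph{Choosing the labels.}
Let $S_0$ be the set of vectors in $(0,1)^m$ whose coordinates are odd multiples of $2^{-L-1}$, so that $|S_0|=2^{Lm}=2^{L^7}$. For $s\in S_0$ write
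\begin{equation}\label{digits}
2^js=\lfloor2^js\rfloor+\tfrac12\mathbf 1+\tau_j(s),\qquad \sigma_j(s)=\operatorname{sign}\tau_j(s)\in\{\pm1\}^m .
\end{equation}
The coordinates of $\tau_j(s)$ are odd multiples of $h_j=2^{j-L-1}$ in $(-1/2,1/2)$, and in particular they are nonzero. The vector $\sigma_j(s)$ lists the $(j+1)$st binary digits of the coordinates of $s$. Therefore $\sigma_0(s),\ldots,\sigma_{j-1}(s)$ determine $\lfloor2^js\rfloor$, and all $L$ of these vectors together determine $s$.

\begin{lemma}\label{labels}
There is a set $S\subseteq S_0$ with $\log|S|\ge L^7-O(L^6\log^2L)$ such that for all $s,y\in S$ and every scale $j$:
\begin{enumerate}
\item[(a)] at most $5L^5$ coordinates of $\tau_j(s)$ have absolute value at most $1/L$;
\item[(b)] $\sigma_j(s)$ and $\sigma_j(y)$ are equal, or differ in more than $L^5\log L$ coordinates.
\end{enumerate}
\end{lemma}

\begin{proof}
For uniform $s\in S_0$, the coordinates of $\tau_j(s)$ are independent and uniformly distributed on $1/(2h_j)$ values. At most $2/(Lh_j)$ of these values lie in $[-1/L,1/L]$, and none does if $h_j>1/L$. The expected number of coordinates counted in (a) is thus at most $4m/L=4L^5$. By \eqref{hoeffding}, (a) fails at some scale with probability at most $2Le^{-2L^4}\le1/2$.

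Let $d=\lfloor L^5\log L\rfloor$. A Hamming ball of radius $d$ in $\{\pm1\}^m$ has at most $(m+1)^d$ points. So there is a greedy coloring $\chi$ of $\{\pm1\}^m$ with at most $(m+1)^d$ colors in which distinct points at distance at most $d$ get distinct colors. Partition the vectors satisfying (a) according to the sequence $\chi(\sigma_0(s)),\ldots,\chi(\sigma_{L-1}(s))$, and let $S$ be a largest class. The number of classes is at most $(m+1)^{dL}=2^{O(L^6\log^2L)}$.
\end{proof}

The label set is $Y=S^k$. We write a label as $y=(y^1,\ldots,y^k)$.

\paragraph{The statistics.}
Let $G=(2^{-L-1}\Z/L\Z)^m$, and regard $S$ as a subset of $G$. For $x,z\in G$ and $y\in S$ define
\[
X_j(x,y)=\big(2^jx+\lfloor2^jy\rfloor+\tfrac12\mathbf 1\big)\bmod L,\qquad Z_j(z)=2^jz\bmod L ,
\]
with coordinates represented in $[0,L)$. For fixed $y$ and uniform $x,z$, each of these vectors is uniformly distributed on $(h_j\Z\cap[0,L))^m$. Its mean is therefore $c_j=\frac{L-h_j}{2}\mathbf 1$. Say that $x$ is \emph{left-balanced} for $y$ if
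\[
|\ip{\sigma_j(y)}{X_j(x,y)-c_j}|\le\Delta\quad\text{for all }j,
\]
and that $z$ is \emph{right-balanced} for $y$ if
\[
|\ip{\sigma_j(y)}{Z_j(z)-c_j}|\le\Delta\quad\text{for all }j .
\]
By \eqref{hoeffding}, each of these two properties fails for a uniform point with probability at most $2Lm^{-2}$.

\paragraph{The masks.}
For $z\in G$ let
\[
T_j(z)=\{i\in[m]:\ Z_j(z)_i\notin[1,L-1)\}.
\]
For uniform $z$, each $i$ belongs to this set independently with probability $2/L$. Hence $|T_j(z)|>3L^5$ with probability at most $2e^{-2L^4}$.

A \emph{mask} is a family $T=(T^a_j)$ of subsets of $[m]$, indexed by $a\in[k]$ and by the scales $j$. Let $\mathcal T$ be the set of masks all of whose members have size at most $3L^5$. For $z=(z^1,\ldots,z^k)\in G^k$, write $T(z)$ for the mask $(T_j(z^a))$.

Given $y\in Y$ and $T\in\mathcal T$, let $y|_T$ be the list of the digits $\sigma_j(y^a)_i$ with $i\in T^a_j$, taken in lexicographic order of $(a,j,i)$ and padded with ones to length $\ell=3kL^6$. Apply Lemma~\ref{counter} to $\Sigma=\{\pm1\}^\ell$, with $\eps/2$ in place of $\eps$, to obtain $\Theta$, $K$, the sets $B_{\xi,a}$ and the maps $\psi_{\xi,a}$.

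\paragraph{The protocol.}
The sets of shares are $\Omega_0=G^k\times\Theta$ and $\Omega_a=G\times\mathcal T\times K$ for $a\in[k]$.

\begin{center}
\fbox{\begin{minipage}{0.92\textwidth}
\begin{protocol}[a label test for $Y=S^k$]\label{prot}\
\begin{enumerate}
\item The dealer, holding $s$, gives $\omega=(x,\theta)$ to $P_0$. He computes $z=x+s\in G^k$ and $T=T(z)$. Provided $T\in\mathcal T$, he gives $P_a$ the share
\[
\pi_{s,a}(\omega)=\big(z^a,\ T,\ \psi_{s|_T,a}(\theta)\big).
\]
\item Given $y$, player $P_a$ with $a\in[k]$ accepts a share $(z^a,T,\kappa)$ if $z^a$ is right-balanced for $y^a$ and $\kappa\in B_{y|_T,a}$.
\item Given $y$, player $P_0$ accepts $\omega=(x,\theta)$ if every $x^a$ is left-balanced for $y^a$, the mask $T(x+y)$ lies in $\mathcal T$, and every $P_a$ would accept $\pi_{y,a}(\omega)$ given $y$.
\end{enumerate}
\end{protocol}
\end{minipage}}
\end{center}

Steps 2 and 3 define the sets $A_{y,a}$ and $A_{y,0}$. Step 3 ensures that $\pi_{y,a}$ is defined on $A_{y,0}$ and maps it into $A_{y,a}$.

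\subsection{The analysis}

\begin{theorem}\label{correct}
For sufficiently large $L$, Protocol~\ref{prot} is a label test with error $\eps$ and leakage $k/(k-1)$.
\end{theorem}

The proof of soundness rests on the following lemma.

\begin{lemma}\label{key}
Let $s,y\in S$, $x\in G$ and $z=x+s$. Suppose that $x$ is left-balanced for both $s$ and $y$, and that $z$ is right-balanced for both $s$ and $y$. Suppose also that, for every $j$, the vectors $\sigma_j(s)$ and $\sigma_j(y)$ agree on $T_j(z)$. Then $y=s$.
\end{lemma}

\begin{proof}
Assume $y\ne s$, and let $j$ be the first scale with $\sigma_j(y)\ne\sigma_j(s)$. Then $\lfloor2^jy\rfloor=\lfloor2^js\rfloor$, and so $X_j(x,y)=X_j(x,s)$. Denote this vector by $X$, and put $Z=Z_j(z)$ and $\tau=\tau_j(s)$. Combining the four balance conditions at scale $j$ gives
\begin{equation}\label{four}
|\ip{\sigma_j(y)-\sigma_j(s)}{Z-X}|\le4\Delta .
\end{equation}

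By \eqref{digits}, $Z\equiv X+\tau\pmod L$. If $i\notin T_j(z)$, then $Z_i-\tau_i$ lies in $[0,L)$, so $Z_i-X_i=\tau_i$ holds as an equality of real numbers. Let $W$ be the set of coordinates in which $\sigma_j(y)$ and $\sigma_j(s)$ differ. By hypothesis $W$ is disjoint from $T_j(z)$. For $i\in W$ we have $\sigma_j(y)_i-\sigma_j(s)_i=-2\operatorname{sign}\tau_i$. Therefore
\[
\ip{\sigma_j(y)-\sigma_j(s)}{Z-X}=-2\sum_{i\in W}|\tau_i| ,
\]
and \eqref{four} yields $\sum_{i\in W}|\tau_i|\le2\Delta$.

It follows that at most $2\Delta L$ elements of $W$ satisfy $|\tau_i|>1/L$. By Lemma~\ref{labels}(a), there are at most $5L^5$ other elements. Hence, for large $L$,
\[
0<|W|\le5L^5+2L^5\sqrt{6\ln L}\le L^5\log L ,
\]
which contradicts Lemma~\ref{labels}(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{correct}]
\emph{Soundness.} Let $\omega=(x,\theta)\in A_{s,0}\cap A_{y,0}$, and suppose $\pi_{s,a}(\omega)\in A_{y,a}$ for all $a\in[k]$. Put $z=x+s$ and $T=T(z)$. The players $P_1,\ldots,P_k$ all hold this same mask, and
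\[
\psi_{s|_T,a}(\theta)\in B_{y|_T,a}\qquad\text{for all }a\in[k].
\]
Lemma~\ref{counter}(i) gives $y|_T=s|_T$. That is, $\sigma_j(y^a)$ and $\sigma_j(s^a)$ agree on $T_j(z^a)$ for all $a$ and $j$.

Now fix $a$. Since $\omega\in A_{s,0}\cap A_{y,0}$, the point $x^a$ is left-balanced for $s^a$ and for $y^a$. Since $\pi_{s,a}(\omega)\in A_{s,a}\cap A_{y,a}$, the point $z^a$ is right-balanced for $s^a$ and for $y^a$. By Lemma~\ref{key}, $y^a=s^a$. Thus $y=s$.

\emph{Completeness.} Fix $y$ and choose $\omega=(x,\theta)$ uniformly. Both $x$ and $z=x+y$ are uniform on $G^k$. The probability that some $x^a$ is not left-balanced for $y^a$, or some $z^a$ is not right-balanced for $y^a$, or $T(z)\notin\mathcal T$, is at most
\[
4kLm^{-2}+2kLe^{-2L^4}\le\eps/2 .
\]
For each remaining $x$, Lemma~\ref{counter}(ii) shows that the conditions involving $\theta$ fail with probability at most $\eps/2$.

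\emph{Privacy.} Let $\mu_a$ be the distribution of $(z^a,T(z),\kappa)$, where $z$ is uniform on $G^k$ conditioned on $T(z)\in\mathcal T$, and $\kappa$ is an independent uniform element of $K$. This distribution does not depend on any label. Fix $y\in Y$ and $v=(z_*,T_*,\kappa_*)\in\Omega_a$. For uniform $\omega=(x,\theta)$, the point $z=x+y$ is uniform on $G^k$ and independent of $\theta$. So Lemma~\ref{counter}(iii) gives
\[
\Pr\big[\omega\in A_{y,0},\ \pi_{y,a}(\omega)=v\big]
\le\Pr\big[z^a=z_*,\ T(z)=T_*\big]\cdot\frac{k}{(k-1)|K|}
\le\frac{k}{k-1}\,\mu_a(v).\qedhere
\]
\end{proof}

\paragraph{The cost of the protocol.}
We have
\[
\log|G|=L^6(L+1+\log L),\qquad \log|\mathcal T|\le3kL^6\log(m+1),\qquad \log|K|=O(L^6\log L).
\]
Consequently, the size $N$ of the test and the number of its labels satisfy
\begin{equation}\label{cost}
\log N\le L^7+C_1L^6\log L,\qquad \log|Y|\ge kL^7-O(L^6\log^2L),
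\end{equation}
for some constant $C_1$.

\paragraph{Conclusion.}
Given $\rho<\rho_r$, take $\eps$ and $C_0$ from Theorem~\ref{recipe-thm}. For large $n$, let $L$ be the largest integer with $L^7+C_1L^6\log L\le\log(n/C_0)$. Then $n\ge C_0N$, and by maximality $\log n=L^7+O(L^6\log L)$. Theorems~\ref{recipe-thm} and~\ref{correct}, together with \eqref{cost}, give
\[
\log\RS_r(n,\rho)\ge\log|Y|-1\ge(r-1)\log n-O(L^6\log^2L).
\]
As $L=\Theta((\log n)^{1/7})$, this proves Theorem~\ref{main}.\qed

\section{Proof of Theorem~\ref{recipe-thm}}\label{recipe-proof}

We first prove a version that allows any leakage.

\begin{lemma}\label{sample}
Consider a label test with label set $Y$, size $N$, error $\eps$ and leakage $\lambda$, and let $n_0\ge N/\eps^2$ be an integer. There is an $r$-partite $r$-graph on at most $(1+k\lambda+k\eps^2)n_0$ vertices whose edges can be partitioned into at least $|Y|/2$ induced matchings, each having at least $(1-2r\eps)n_0$ edges.
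\end{lemma}

\begin{proof}
Choose $\omega_1,\ldots,\omega_{n_0}\in\Omega_0$ uniformly and independently, and let $V_0=[n_0]$. For $a\in[k]$, let $V_a$ consist of $b_a(v)=\lceil\lambda n_0\mu_a(v)\rceil$ copies of each $v\in\Omega_a$. Then $|V_a|\le\lambda n_0+N\le(\lambda+\eps^2)n_0$, which gives the bound on the number of vertices.

\paragraph{The matchings.}
Fix $y\in Y$. For $a\in[k]$ and $v\in\Omega_a$, let $F_a(v)$ be the number of indices $i$ with $\omega_i\in A_{y,0}$ and $\pi_{y,a}(\omega_i)=v$. This is a binomial random variable, and by privacy its mean is at most $b_a(v)$. Hence
\[
\E\max\{F_a(v)-b_a(v),0\}\le\sqrt{\operatorname{Var}F_a(v)}\le\sqrt{\E F_a(v)} .
\]
Since $\sum_v\E F_a(v)\le n_0$, the Cauchy--Schwarz inequality bounds the sum of these expectations over $v\in\Omega_a$ by $\sqrt{Nn_0}\le\eps n_0$.

Discard the indices $i$ with $\omega_i\notin A_{y,0}$. Then, for each $a$ and $v$ in turn, discard as few of the indices counted by $F_a(v)$ as needed to leave at most $b_a(v)$ of them. By completeness and the last estimate, the expected number of discarded indices is at most $(k+1)\eps n_0=r\eps n_0$. Join every remaining $i$ to a copy of $\pi_{y,a}(\omega_i)$ in each $V_a$, using distinct copies for distinct indices. The resulting edges form a matching $M_y$.

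Fix a sample for which the number of discarded indices, averaged over $y\in Y$, is at most $r\eps n_0$. By Markov's inequality, at least half of the labels $y$ satisfy $|M_y|\ge(1-2r\eps)n_0$. Let $H$ be the union of the matchings of these labels.

\paragraph{The matchings are induced.}
Suppose that all vertices of an edge $e\in M_s$ are covered by $M_y$, and let $i$ be the vertex of $e$ in $V_0$. Both matchings cover $i$, so $\omega_i\in A_{s,0}\cap A_{y,0}$. The vertex of $e$ in $V_a$ is a copy of $\pi_{s,a}(\omega_i)$. Every vertex of $V_a$ covered by $M_y$ is a copy of an element of $A_{y,a}$, and so $\pi_{s,a}(\omega_i)\in A_{y,a}$. By soundness, $s=y$. Thus the matchings are pairwise edge-disjoint, and each is induced in $H$.
\end{proof}

To deduce Theorem~\ref{recipe-thm}, apply Lemma~\ref{sample} with $\lambda=k/(k-1)$ and
\[
n_0=\lfloor n/(1+k\lambda+k\eps^2)\rfloor ,
\]
and add isolated vertices to reach $n$ vertices in total. Each matching covers at least $r(1-2r\eps)n_0$ vertices, and
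\[
\frac{r}{1+k\lambda}=\frac{r(k-1)}{k^2+k-1}=\rho_r .
\]
Choose $\eps$ so small that $r(1-2r\eps)/(1+k\lambda+k\eps^2)>\rho$. If $C_0$ is large enough, then $n\ge C_0N$ implies both $n_0\ge N/\eps^2$ and $r(1-2r\eps)n_0\ge\rho n$.\qed

\section{Upper bounds and streaming}\label{conseq}

\subsection{Proof of Proposition~\ref{upper}}

Let the edge set $E$ of an $n$-vertex $r$-graph be partitioned into $t$ induced matchings, each covering at least $\rho n$ vertices. Then $r|E|\ge\rho nt$.

For the second assertion we use the degree count of \cite{FHS}. An edge $e$ is fully covered by its own matching, and every other matching misses one of its vertices. So $\sum_{v\in e}\deg v\le(r-1)t+1$. Summing over $e$ and applying the Cauchy--Schwarz inequality gives
\[
\frac{(r|E|)^2}{n}\le\sum_v(\deg v)^2\le|E|\big((r-1)t+1\big).
\]
Hence $r\rho t\le(r-1)t+1$, as claimed.

For the first assertion we follow the argument of \cite{RSz}, using the weak regularity lemma for hypergraphs \cite{Ch}. It states that for each $\eta>0$, the vertices of any large $r$-graph can be partitioned into nearly equal classes, whose number is at least $1/\eta$ and bounded in terms of $\eta$ and $r$, so that all but an $\eta$ fraction of the $r$-tuples of classes are \emph{regular}. Regular means that passing to subsets of relative size at least $\eta$ in the $r$ classes changes the density by at most $\eta$.

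Suppose $t\ge\delta n^{r-1}$, where $\delta>0$ is fixed and $n$ is large. Delete the edges that meet a class twice, lie in an irregular tuple, or lie in a tuple of density at most $2\eta$. This deletes $O(\eta n^r)$ edges, which is at most half of $E$ if $\eta$ is small enough. We also take $\eta<\rho/(2r)$. Some matching $M$ then keeps more than $\eta n$ edges.

The classes in which $M$ covers less than an $\eta$ fraction of the vertices contain at most $\eta n$ covered vertices in total. So one of the kept edges of $M$ avoids all of these classes. This edge lies in a regular tuple of density more than $2\eta$, and $M$ covers at least an $\eta$ fraction of each class of the tuple. The vertices covered by $M$ therefore span $\Omega(n^r)$ edges, which is impossible since $M$ is induced.\qed

\subsection{Proof of Theorem~\ref{stream}}

The reduction is the one used for graphs in \cite{GKK}. For $\rho<\rho_r$, put $q=\lceil\rho n/r\rceil$ and $u=n-rq$. As $n\to\infty$ and then $\rho\to\rho_r$, the quotient $u/q$ tends to $\frac{r-1}{r-2}$, so $u/(u+q)$ tends to $\frac{r-1}{2r-3}$. We can thus fix $\rho<\rho_r$ and $\eta>0$ such that, for all large $n$,
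\begin{equation}\label{ratio}
\alpha\big(u+(1-2\eta)q\big)\ge u+\eta q .
\end{equation}
Theorem~\ref{main} gives an $n$-vertex $r$-graph $H$ that is the edge-disjoint union of $t=n^{r-1-o(1)}$ induced matchings $M_y$. Deleting edges keeps the matchings induced, so we may assume that each has exactly $q$ edges.

Give every vertex of $H$ its own $r-1$ new vertices, for a total of $rn$ vertices. The first part of the stream is a random subhypergraph $H'$ of $H$, in which each edge is kept independently with probability $1-\eta$. For the second part choose one of the $t$ labels $y$ uniformly. For each of the $u$ vertices of $H$ missed by $M_y$, present the edge formed by this vertex and its $r-1$ new vertices.

With probability $1-o(1)$ the input has a matching of size at least $u+(1-2\eta)q$. Since $M_y$ is induced, every input edge outside $M_y$ contains one of the $u$ missed vertices. Hence a matching contains at most $u$ such edges. By \eqref{ratio}, a successful output then contains at least $\eta q$ edges of $M_y\cap H'$.

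Suppose the algorithm uses at most $b$ bits. Fix its random choices so that the following holds with probability at least $3/5$ over $(H',y)$: the set $F$ of output edges that belong to $M_y$ has size at least $\eta q$ and is contained in $H'$. The set $F=F(w,y)$ depends only on $y$ and on the memory state $w$ reached after reading $H'$.

With probability at least $1/5$ over $H'$, this event occurs for at least $t/2$ labels. In that case there are a state $w$ and a set $J$ of labels such that $\bigcup_{y\in J}F(w,y)$ has at least $\eta qt/2$ edges, all of them in $H'$. A union bound over $w$ and $J$ gives
\[
\tfrac15\le2^{b+1}\cdot2^t\cdot(1-\eta)^{\eta qt/2}.
\]
Therefore $b=\Omega(qt)=n^{r-o(1)}$. The input has $rn$ vertices and $r$ is fixed, so the theorem follows.\qed

\section{Summary}\label{summary}

The table compares the label test of Section~\ref{example} with Protocol~\ref{prot}. Both give matchings that cover any fixed fraction $\rho<\rho_r$ of the vertices.

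\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|p{3.8cm}|p{4.6cm}|p{5.6cm}|}
\hline
& Section~\ref{example} (after \cite{F,GKK}) & Protocol~\ref{prot}\\
\hline
Digits checked by Lemma~\ref{counter} & all of them & an $O(1/L)$ fraction, selected by the mask\\
\hline
Role of $P_0$ in soundness & none & rejects unbalanced points, without seeing the mask\\
\hline
Number of labels & $2^\ell$ & $2^{(r-1-o(1))L^7}$\\
\hline
Size of the test & $2^{O(\ell\log\ell)}$ & $2^{(1+o(1))L^7}$\\
\hline
Number of matchings & $n^{\Omega(1/\log\log n)}$ & $n^{r-1-o(1)}$\\
\hline
\end{tabular}
\end{center}

The two limitations of the result have the same source. Lemma~\ref{counter} needs at least two players who know the mask, while the player who holds $x$ must not know it, since $x$ and $T(x+s)$ together reveal a great deal about $s$. This takes three players, and so the argument gives nothing for graphs. Moreover, only the $r-1$ players who know the mask take part in Lemma~\ref{counter}, which is why we obtain $\rho_r$ rather than $1-1/r$. We leave open whether $\RS_r(n,\rho)=n^{r-1-o(1)}$ also holds for $\rho_r\le\rho<1-1/r$, and whether $\RS_2(n,\rho)=n^{1-o(1)}$ for some fixed $\rho>0$.

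\end{document}
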